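# Particle density in diffusion-limited annihilating systems on inhomogeneous graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fair coin flips assign a particle of type $A$ or $B$ to each vertex of a graph. The two types perform continuous-time random walks at possibly different rates, and opposite types annihilate on contact. Physicists predicted in 1984 that on a fractal of spectral dimension $d_s<4$ the density decays like $t^{-d_s/4}$. We prove this, up to constant factors and for all positive jump rates, on bounded-degree unimodular random graphs whose return probabilities satisfy a moment condition. In particular, the density has order $t^{-1/3}$ on the incipient infinite cluster in high dimension. We also show that the jump rates can change the decay exponent. This happens on a stationary subgraph of $\mathbb Z^4$, and the same construction shows that the moment threshold in our upper bound is sharp.

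## 1. Introduction

We study the two-type diffusion-limited annihilating system (DLAS) on graphs that need not have any symmetry. Each vertex starts with one particle, whose type is $A$ or $B$ according to an independent fair coin. The particles follow independent simple random walks, with jump rates $\lambda_A$ and $\lambda_B$. A particle that jumps onto a site held by the other type is removed together with one particle there. We ask how fast $\rho_t$, the expected number of $A$-particles at the root, tends to zero.

The model describes the reaction $A+B\to\varnothing$. Rate equations give decay of order $1/t$, but the authors of [19, 23] argued that fluctuations in the initial configuration slow the reaction in low dimension. Bramson and Lebowitz [9] proved that on $\mathbb Z^d$, with equal jump rates and Poisson initial conditions,
$$\rho_t\asymp t^{-\min(d,4)/4}.$$

The exponent is expected not to depend on the rates, but their proof uses $\lambda_A=\lambda_B$. For unequal rates, Cabezas, Rolla, and Sidoravicius [10] proved $\rho_t\ge c/t$ on a class of transitive graphs. Johnson, Junge, Lyu, and Sivakoff [13] proved $\rho_t\ge c(t\log t)^{-d/4}$ on $\mathbb Z^d$ for $d\le3$. Upper bounds with $\lambda_B=0$ were obtained on $\mathbb Z$ in [13, 21], and recently on every $\mathbb Z^d$, in discrete time, by Bou-Rabee and Panagiotis [6].

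Much of the physical interest in the reaction concerns disordered substrates. Meakin and Stanley [18] and Kang and Redner [16] predicted that on a fractal
$$\rho_t\approx t^{-d_s/4},\tag{1}$$
where the *spectral dimension* $d_s$ is defined by the decay $t^{-d_s/2}$ of the return probability. For critical percolation clusters with $d_s=4/3$, this gives $t^{-1/3}$. We know of no earlier proof of (1) on a fractal or a percolation cluster, even for equal rates.

Unequal rates raise a specific difficulty on such graphs. If the graph is transitive and unimodular, or if the rates agree, then the two types have the same expected density at every vertex. In general they do not. Where the reaction is slow, the faster type leaves and the slower type stays behind. The resulting separation of charge survives averaging over the particles.

We show that this separation is governed by a Bellman equation. Under a moment condition the separation does not affect the order of the density, and (1) holds. Without that condition it can build up from one scale to the next and change the exponent.

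### 1.1. Statement of results

Throughout, $\lambda_A=1$ and $\lambda_B=\lambda\in[0,1]$. The rooted graph $(G,\mathbf 0)$ is random, connected, and unimodular, with degrees between $1$ and $D$. Examples include invariant random subgraphs of $\mathbb Z^d$ and local limits of finite graphs. The density $\rho_t$ is averaged over $G$. Let $V_t$ be the total time spent at the root by $A$-particles up to time $t$, so that $\mathbb EV_t=\int_0^t\rho_s\,ds$.

Let $p_t(x)$ be the return probability to $x$ at time $t$ of the rate-1 walk, divided by $\deg x$. Our moment condition is that, for some constant $C_0$,
$$\mathbb E\big[p_t(\mathbf 0)^{q/2}\big]\le C_0\,t^{-q\gamma}\qquad\text{for all }t\ge1.\tag{$H_{q,\gamma}$}$$

**Theorem 1.1.** *Let $0<d_s<4$. Suppose that $\mathbb E\sqrt{p_t(\mathbf 0)}\ge ct^{-d_s/4}$ for $t\ge1$, and that $(H_{q,d_s/4})$ holds for some $q\ge2$ with $q>4/(4-d_s)$. Then for every $0<\lambda\le1$,*
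$$\rho_t\asymp t^{-d_s/4}\qquad(t\ge1).$$

When $d_s<2$ one can take $q=2$, so the only upper bound needed is on the averaged return probability. The lattices $\mathbb Z^d$ with $d\le3$ satisfy the hypotheses, but our concern is with graphs like the following.

**Theorem 1.2.** *Let $0<\lambda\le1$.*

*(a) On the incipient infinite cluster of bond percolation on $\mathbb Z^d$ with $d$ sufficiently large, $\rho_t\asymp t^{-1/3}$.*

*(b) On the infinite cluster of supercritical bond percolation on $\mathbb Z^d$, conditioned to contain the root, $\rho_t\asymp t^{-d/4}$ for $d=2,3$, and $\rho_t\le t^{-1+o(1)}$ for $d\ge4$.*

*(c) On the uniform spanning tree of $\mathbb Z^2$, $\rho_t\asymp t^{-4/13}$.*

*(d) On any local limit of the uniformly rooted Sierpinski gasket graphs, $\rho_t\asymp t^{-\log3/\log25}$.*

Theorem 1.1 combines two general bounds.

**Theorem 1.3.** *Suppose that $(H_{q,\gamma})$ holds with $q>1$ and $0<\gamma<1$. Then $\rho_t\le Ct^{-\gamma}$ in each of the following cases:*

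*(a) $q\ge2$, $\gamma<1-1/q$, and $0<\lambda\le1$;*

*(b) $\lambda_0\le\lambda\le1$, where $\lambda_0<1$ depends only on $q$ and $\gamma$.*

*The constant $C$ depends only on $D,q,\gamma,C_0$, and $\lambda$.*

**Theorem 1.4.** *There is $c=c(D)>0$ such that $\mathbb EV_t\ge ct\,\mathbb E\sqrt{p_{2t}(\mathbf 0)}$ for all $t>0$ and all $0\le\lambda\le1$.*

Our last two results show that the rates can matter. Let $\underline\theta(\lambda)$ and $\overline\theta(\lambda)$ be the lower and upper limits of $\log\mathbb EV_t/\log t$ as $t\to\infty$. Mean-field decay corresponds to the value $0$.

**Theorem 1.5.** *There is a translation-invariant, ergodic, connected spanning subgraph of $\mathbb Z^4$, made $8$-regular by adding loops, on which*

*(a) $\underline\theta(1)=\overline\theta(1)=0$, and $\overline\theta(\lambda)\to0$ as $\lambda\uparrow1$;*

*(b) $0<\underline\theta(\lambda)\le\overline\theta(\lambda)\le1/3$ for every $0<\lambda<1$;*

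*(c) $\underline\theta(\lambda)\to1/3$ as $\lambda\downarrow0$.*

On this graph, any difference between the rates destroys mean-field decay, and the exponents take infinitely many values as $\lambda$ varies.

**Theorem 1.6.** *Let $q\ge2$ and $1-1/q<\gamma<1$. There are a unimodular graph satisfying $(H_{q,\gamma})$ and a rate $\lambda\in(0,1)$ such that $\underline\theta(\lambda)>1-\gamma$. Thus the threshold $1-1/q$ in Theorem 1.3(a) cannot be raised.*

We do not prove an upper bound for $\lambda=0$, or a matching lower bound on $\rho_t$ when $d_s\ge4$. We also do not determine the exact exponent in Theorem 1.5 for $0<\lambda<1$.

### 1.2. Definitions and notation

Let $K$ be the simple random walk kernel of $G$, with each loop counted once in the degree. Put
$$\Delta=K-I,\qquad P_t=e^{t\Delta},\qquad p_t(x,y)=P_t(x,y)/\deg y.$$
The kernel $p_t(x,y)$ is symmetric, and $p_t(x)=p_t(x,x)$ is at most $1$ and nonincreasing in $t$. We also use
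$$J_T=(I-T\Delta)^{-1}=\frac1T\int_0^\infty e^{-v/T}P_v\,dv,\qquad f_t(x)=\frac1t\int_0^t\sqrt{p_v(x)}\,dv.$$

Unimodularity is the mass transport principle [1]: for nonnegative isomorphism-invariant $F$,
$$\mathbb E\sum_xF(G,\mathbf 0,x)=\mathbb E\sum_xF(G,x,\mathbf 0).$$
For an isomorphism-invariant function $g(G,x)$, set
$$\langle g\rangle=\mathbb E[\deg(\mathbf 0)\,g(G,\mathbf 0)],\qquad\|g\|_q=\langle|g|^q\rangle^{1/q}.$$
Mass transport gives $\langle gP_th\rangle=\langle hP_tg\rangle$. Hence $P_t$ is a symmetric Markov semigroup, and it contracts every $\|\cdot\|_q$. Stein's analyticity theorem for such semigroups [22, Chapter III, Theorem 1] implies
$$\|\Delta P_tg\|_q\le C_qt^{-1}\|g\|_q\qquad(1<q<\infty),\tag{2}$$
where $C_q$ depends only on $q$.

Write $\mathbb E_G$ and $\operatorname{Var}_G$ for mean and variance given $G$. Let $a_t(x)$ and $b_t(x)$ count the $A$- and $B$-particles at $x$ at time $t$, and define
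$$\alpha_t(x)=\frac{\mathbb E_Ga_t(x)}{\deg x},\qquad\beta_t(x)=\frac{\mathbb E_Gb_t(x)}{\deg x},\qquad\mu_t=\min(\alpha_t,\beta_t).$$
Then $\rho_t=\langle\alpha_t\rangle$. We call $\mu_t$ the *overlap*. When $q$ is fixed, we write
$$N(t)=\|\alpha_t\|_q^q+\|\beta_t\|_q^q.$$
Finally, $\Phi(u)=\max(u,\lambda u)$.

### 1.3. Overview of proofs

**Theorems 1.1–1.4, the density bounds.** We introduce a smoothed occupation time $W_t$ with $\langle W_t\rangle=\mathbb EV_t$. It satisfies the exact equation
$$\partial_tW=\Phi(\Delta W)+\mu.$$
Thus $W$ is the largest amount of overlap that a walker can collect if it may choose its speed in $[\lambda,1]$. For $\lambda=0$ there is a precedent in the optimal stopping problems of [6, 7].

The overlap cannot be much larger than the fluctuations unless many particles are being annihilated. To prove this, we bound the fluctuations using the tracers of [10] and the Efron–Stein inequality, and then count collisions between particle trajectories.

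We then show that, in $\|\cdot\|_q$, overlap created near time $t$ is amplified by at most a factor of order $(T/t)^{1/q}$ by time $T$. The contributions of the different scales are summable when $\gamma<1-1/q$.

**Theorems 1.5 and 1.6, dependence on the rates.** The equation $\partial_tW=\Phi(\Delta W)$ is a lattice version of Barenblatt's equation. Its solutions decay with an exponent that depends on $\lambda$; see [15], and [2, 11] for controlled random walks. We build a graph with sparse regions of slow reaction, each of which creates a bump in $W$. When $\lambda<1$, these bumps decay slowly enough to dominate $\mathbb EV_t$.

### 1.4. Organization

Section 2 states the lemmas, and Section 3 proves them. Theorems 1.1–1.4 are proved in Section 4, and Theorems 1.5 and 1.6 in Section 5. Two standard random walk estimates appear in the appendix.

## 2. Key lemmas

The lemmas have the following roles.

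- Lemma 2.1 defines $W$ and gives its equation.
- Lemma 2.2 is the source of all our lower bounds.
- Lemma 2.3 bounds fluctuations. It is needed only for Lemma 2.4, which controls the overlap.
- Lemmas 2.5 and 2.6 pass from the overlap to $W$, and from $W$ back to the densities.

**Lemma 2.1.** *Let $0\le\lambda\le1$. We have*
$$\alpha_{t+u}\le P_u\alpha_t,\qquad\beta_{t+u}\le P_{\lambda u}\beta_t,\tag{3}$$
*so $\rho_t$, $\|\alpha_t\|_q$, and $\|\beta_t\|_q$ are nonincreasing. Moreover,*
$$W_t:=\int_0^tP_{\lambda(t-r)}\alpha_r\,dr=\int_0^tP_{t-r}\beta_r\,dr.\tag{4}$$
*This function satisfies $\langle W_t\rangle=\mathbb EV_t$ and*
$$\alpha_t-\beta_t=(1-\lambda)\Delta W_t,\qquad\partial_tW_t=\Phi(\Delta W_t)+\mu_t.\tag{5}$$

**Lemma 2.2.** *For $0\le\lambda\le1$ and every vertex $x$, we have $W_t(x)\ge c(D)\,t\sqrt{p_{2t}(x)}$.*

**Lemma 2.3.** *For $r,u>0$ and every vertex $x$,*
$$\operatorname{Var}_G\Big(\sum_za_r(z)p_u(z,x)\Big)\le e\,(1+2r/u)\,p_u(x).$$
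*The same bound holds with $b_r$ in place of $a_r$.*

In the remaining lemmas, $0<\lambda\le1$. Let
$$\nu_{r,u}=\min(P_u\alpha_r,P_{\lambda u}\beta_r).$$
By (3), $\mu_{r+u}\le\nu_{r,u}$.

**Lemma 2.4.** *For $q>1$ and $r,s>0$,*
$$\frac1s\int_{s/2}^s\|\nu_{r,u}\|_q^q\,du\le C_q\big(N(r)-N(r+s)\big)+C_q\lambda^{-2q}(1+r/s)^q\|f_s\|_q^q.$$

**Lemma 2.5.** *Let $q\ge2$ and $M(t)=\big(\frac1t\int_t^{2t}\|\mu_r\|_q^q\,dr\big)^{1/q}$. Then*
$$\|W_T\|_q\le\frac{2T}{\lambda}\sum_{j\ge1}2^{-j(1-1/q)}M(2^{-j}T).$$

**Lemma 2.6.** *For $q>1$ and $T>0$, we have $N(2T/\lambda)^{1/q}\le C_q\|W_T\|_q/T$.*

## 3. Process construction and proofs of key lemmas

### 3.1. Tracers and the proof of Lemma 2.3

We use the construction of [10], and check that it needs no symmetry. Fix $G$. Give each vertex $y$ an independent mark consisting of a type, a rate-1 walk from $y$, and a uniform priority in $[0,1]$. The particle starting at $y$ is labeled $y$. Its *putative trajectory* is its walk, run at speed $1$ or $\lambda$ according to its type, and continued after the particle dies. A living particle that jumps onto living particles of the other type dies together with the one of highest priority.

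First use only the particles in a finite set $\Lambda$, and compare this system with the one in which $y\in\Lambda$ is omitted. The two sets of living particles always differ by exactly one particle. Indeed, the identity of the extra particle can change in only two ways.

- The extra particle jumps and kills another particle. The victim, which is still alive in the other system, becomes the extra particle.
- The extra particle is killed by an arriving particle. In the other system, the arrival either survives or kills a different particle at that site. The arrival or that second victim, respectively, becomes the extra particle.

In both cases the old and new extra particles are at the same site. The position $X^y_t$ of the extra particle, called the *tracer*, therefore starts at $y$ and jumps according to $K$ at a predictable rate in $\{1,\lambda\}$.

Adding $y$ changes the history of a site $x$ up to time $t$ only if the tracer visits $x$. This has probability at most $\mathbb P(\operatorname{Poi}(t)\ge\operatorname{dist}(x,y))$, which is summable in $y$ because degrees are bounded. Thus the systems converge locally in probability as $\Lambda$ exhausts $G$, and the limit does not depend on the exhaustion. This limit is the DLAS. All particle counts are dominated by counts of putative trajectories, which have uniformly bounded second moments.

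*Proof of Lemma 2.3.* By dominated convergence, we may take $\Lambda$ finite. Put $g=p_u(\cdot,x)$ and $F=\sum_za_r(z)g(z)$. Let $F_y$ be the same sum with particle $y$ omitted. It does not depend on the mark at $y$, and $|F-F_y|\le g(X_r^y)$. The Efron–Stein inequality [8, Theorem 3.1] gives
$$\operatorname{Var}_GF\le\sum_{y\in\Lambda}\mathbb E_G\,g(X_r^y)^2.$$

Let $H=J_r(g^2+2rg|\Delta g|)$. Since $\Delta(g^2)\ge2g\Delta g$,
$$g^2=J_r\big(g^2-r\Delta(g^2)\big)\le H.$$
Also $H\ge0$ and $\Delta H\le H/r$. The tracer jumps at rate at most $1$, so $e^{-t/r}H(X^y_t)$ is a supermartingale. Hence $\mathbb E_G\,g(X_r^y)^2\le eH(y)$.

Write $|\cdot|_2$ for the degree-weighted $\ell^2$ norm on $G$. Since $J_r$ preserves degree-weighted sums,
$$\sum_yH(y)\le|g|_2^2+2r|g|_2|\Delta g|_2.$$
We have $|g|_2^2=p_{2u}(x)\le p_u(x)$. By the spectral theorem,
$$|\Delta g|_2=|\Delta P_{u/2}\,p_{u/2}(\cdot,x)|_2\le u^{-1}\sqrt{p_u(x)}.$$
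This proves the bound for $a_r$. The proof for $b_r$ is identical. ∎

### 3.2. Mean densities and the proofs of Lemmas 2.1 and 2.2

*Proof of Lemma 2.1.* Let $\deg(x)R_t(x)$ be the mean rate of annihilations at $x$, given $G$. It is nonnegative and bounded. By reversibility,
$$\partial_t\alpha=\Delta\alpha-R,\qquad\partial_t\beta=\lambda\Delta\beta-R.$$
Therefore
$$\alpha_r=P_r\alpha_0-\int_0^rP_{r-u}R_u\,du,\qquad\beta_r=P_{\lambda r}\beta_0-\int_0^rP_{\lambda(r-u)}R_u\,du.$$
The same formulas started at time $t$ give (3).

Let $\Pi_t=\int_0^tP_{\lambda(t-r)+r}\,dr$. This also equals $\int_0^tP_{(t-r)+\lambda r}\,dr$. On substituting the formulas for $\alpha_r$ and $\beta_r$, each integral in (4) acquires the same term $-\int_0^t\Pi_{t-u}R_u\,du$. Thus
$$\int_0^tP_{\lambda(t-r)}\alpha_r\,dr-\int_0^tP_{t-r}\beta_r\,dr=\Pi_t(\alpha_0-\beta_0).\tag{6}$$
Since $\alpha_0=\beta_0$, this proves (4). Clearly $\langle W_t\rangle=\int_0^t\langle\alpha_r\rangle\,dr=\mathbb EV_t$.

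Differentiating the two expressions in (4) gives
$$\partial_tW=\lambda\Delta W+\alpha=\Delta W+\beta.$$
This proves the first identity in (5). The two sums are equal, so the larger of $\lambda\Delta W$ and $\Delta W$ is paired with the smaller of $\alpha$ and $\beta$. This proves the second. ∎

*Proof of Lemma 2.2.* Identity (6) also holds for the mean densities conditioned on the initial signs $\zeta_0=a_0-b_0$. Its right side at $x$ is then
$$\sum_z\pi(z)\zeta_0(z),\qquad\text{where }\pi(z)=\int_0^tp_{\lambda(t-r)+r}(x,z)\,dr.$$
Both integrals on the left of (6) are nonnegative, so the first is at least the positive part of this sum. Averaging over $\zeta_0$ and using Khintchine's inequality gives
$$W_t(x)\ge c\Big(\sum_z\pi(z)^2\Big)^{1/2}.$$
By the semigroup property and the monotonicity of $p_v(x)$,
$$D\sum_z\pi(z)^2\ge\sum_z\deg(z)\pi(z)^2\ge t^2p_{2t}(x).\qquad∎$$

### 3.3. Counting collisions and the proof of Lemma 2.4

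The idea is to give weights to collisions of putative trajectories after time $r$, so that each particle typically receives total weight at most $1$. Every colliding pair contains a particle that dies. The total weight is therefore controlled by the number of deaths.

*Proof of Lemma 2.4.* Write $\bar\alpha_u=P_u\alpha_r$ and $\bar\beta_u=P_{\lambda u}\beta_r$. These are the means, given $G$, of
$$A_u(x)=\sum_za_r(z)p_u(z,x),\qquad B_u(x)=\sum_zb_r(z)p_{\lambda u}(z,x).$$
Set $\sigma=14\lambda^{-2}(1+r/s)f_s$. Since $\sqrt{p_{\lambda s/2}}\le2f_s/\lambda$, Lemma 2.3 gives
$$\operatorname{Var}_GA_u(x),\ \operatorname{Var}_GB_u(x)\le\sigma(x)^2/4\qquad(s/2\le u\le s).\tag{7}$$

**Step 1: the weights.** Fix a level $h>0$, and let $\mathcal H_A=\{\bar\alpha_s>h\}$ and $\mathcal H_B=\{\bar\beta_s>h\}$. Let $\Gamma$ be the set of pairs $(u,x)$ with $u\in[s/2,s]$ such that
$$\nu_{r,u}(x)>2h,\qquad\sigma(x)\le h,\qquad P_{s-u}(x,\mathcal H_A^c)\le\tfrac18,\qquad P_{\lambda(s-u)}(x,\mathcal H_B^c)\le\tfrac18.$$
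Let $\Gamma'$ be the random subset of $\Gamma$ where $A_u(x)\ge h$ and $B_u(x)\ge h$. By (7) and Chebyshev's inequality, each point of $\Gamma$ lies in $\Gamma'$ with probability at least $1/2$, given $G$. Define
$$w_u(x)=\frac{h}{\deg(x)A_u(x)B_u(x)}\quad\text{on }\Gamma',\qquad w_u(x)=0\quad\text{elsewhere}.$$

Let $\mathcal F$ be generated by $G$, the types and priorities, and the putative trajectories up to time $r$. Let $i$ range over the $A$-particles alive at time $r$, and $j$ over the $B$-particles alive at time $r$. Write $X_i(u)$ and $Y_j(u)$ for their putative positions at time $r+u$. Given $\mathcal F$, these are independent walks and $w$ is fixed. The conditional expected numbers of them at $x$ are $\deg(x)A_u(x)$ and $\deg(x)B_u(x)$. Put
$$L_{ij}=\frac1s\int_{s/2}^sw_u(X_i(u))\,\mathbf 1\{X_i(u)=Y_j(u)\}\,du,\qquad Z_i=\sum_jL_{ij},\qquad Z_j'=\sum_iL_{ij}.$$

We measure sums over particles by their mean per vertex. By mass transport, it does not matter whether a term is charged to a particle's starting vertex, its final position, or the collision site. Let $I$ be the mean per vertex of $\sum_{i,j}L_{ij}$. Charging to the collision site gives
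$$I=\frac hs\int_{s/2}^s\mathbb E\big[\deg(\mathbf 0)\mathbf 1_{\Gamma'}(u,\mathbf 0)\big]\,du\ \ge\ \frac h{2s}\int_{s/2}^s\langle\mathbf 1_\Gamma(u,\cdot)\rangle\,du.\tag{8}$$
The equality also shows that $I<\infty$.

**Step 2: few particles receive a large weight.** Since $\deg(x)w_u(x)B_u(x)\le1$,
$$\mathbb E[Z_i\mid\mathcal F,X_i]\le\tfrac12.$$
Suppose that $X_i(u)=Y_j(u)=x$ with $(u,x)\in\Gamma$. Because $w(z)\le1/(h\deg z)$, the expected later contribution to $L_{ij}$ is at most
$$\frac1{hs}\int_0^s\sum_z\frac{P_v(x,z)P_{\lambda v}(x,z)}{\deg z}\,dv=\frac1{hs}\int_0^sp_{(1+\lambda)v}(x)\,dv\le\frac{f_s(x)}h\le\frac18.$$
The Markov property therefore gives $\mathbb E[L_{ij}^2\mid\mathcal F]\le\frac14\mathbb E[L_{ij}\mid\mathcal F]$.

Given $\mathcal F$ and $X_i$, the variables $L_{ij}$ are independent. Also, $(z-1)^+\le\frac12(z-m)^2$ whenever $m\le\frac12$. Hence
$$\mathbb E[(Z_i-1)^+\mid\mathcal F]\le\frac12\sum_j\mathbb E[L_{ij}^2\mid\mathcal F]\le\frac18\,\mathbb E[Z_i\mid\mathcal F].\tag{9}$$
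The Markov property and the third condition defining $\Gamma$ give
$$\mathbb E\big[Z_i\mathbf 1\{X_i(s)\notin\mathcal H_A\}\bigm|\mathcal F\big]\le\frac18\,\mathbb E[Z_i\mid\mathcal F].\tag{10}$$
The same arguments apply to $Z_j'$, with $\mathcal H_B$ in place of $\mathcal H_A$.

**Step 3: collisions force deaths.** Call a particle *dead* if it has died by time $r+s$. If $L_{ij}>0$, then $i$ or $j$ is dead, since living particles of opposite types never share a site. Thus each $L_{ij}$ is counted in $Z_i\mathbf 1\{i\text{ dead}\}$ or in $Z_j'\mathbf 1\{j\text{ dead}\}$. Furthermore,
$$Z_i\mathbf 1\{i\text{ dead}\}\le(Z_i-1)^++Z_i\mathbf 1\{X_i(s)\notin\mathcal H_A\}+\mathbf 1\{i\text{ dead},\,X_i(s)\in\mathcal H_A\}.$$
By (9) and (10), the first two terms each have mean per vertex at most $I/8$. The last has mean per vertex $\langle(\bar\alpha_s-\alpha_{r+s})\mathbf 1_{\mathcal H_A}\rangle$. Adding the corresponding bound for $B$ and rearranging,
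$$I\le2\big\langle(\bar\alpha_s-\alpha_{r+s})\mathbf 1\{\bar\alpha_s>h\}\big\rangle+2\big\langle(\bar\beta_s-\beta_{r+s})\mathbf 1\{\bar\beta_s>h\}\big\rangle.\tag{11}$$

**Step 4: integration over the level.** By the definition of $\Gamma$,
$$\begin{aligned}\mathbf 1\{\nu_{r,u}>2h\}\le{}&\mathbf 1_\Gamma(u,\cdot)+\mathbf 1\{\sigma>h\}+8\,\mathbf 1\{\bar\alpha_u>2h\}P_{s-u}\mathbf 1\{\bar\alpha_s\le h\}\\&+8\,\mathbf 1\{\bar\beta_u>2h\}P_{\lambda(s-u)}\mathbf 1\{\bar\beta_s\le h\}.\end{aligned}$$
Apply $\langle\cdot\rangle$, and integrate against $qh^{q-1}\,dh$ on $(0,\infty)$ and $du/s$ on $[s/2,s]$. The left side becomes $2^{-q}$ times the quantity in the lemma. The second term on the right contributes at most $\|\sigma\|_q^q$.

By (8) and (11), the first term contributes at most $4q/(q-1)$ times the sum of
$$\big\langle(\bar\alpha_s-\alpha_{r+s})\bar\alpha_s^{q-1}\big\rangle\le\|\bar\alpha_s\|_q^q-\|\alpha_{r+s}\|_q^q\le\|\alpha_r\|_q^q-\|\alpha_{r+s}\|_q^q$$
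and its analogue for $\beta$. Here we used $\alpha_{r+s}\le\bar\alpha_s$.

For the third term, let $S$ be an independent rate-1 walk from the root, and include it in the average $\langle\cdot\rangle$. Put $F=\bar\alpha_u(S_0)$ and $F'=\bar\alpha_s(S_{s-u})$. The integral over $h$ is at most $8\langle F^q\mathbf 1\{F>2F'\}\rangle$. By strict convexity and homogeneity,
$$F^q\mathbf 1\{F>2F'\}\le C_q\big(F^q-F'^q-qF'^{q-1}(F-F')\big).$$
Symmetry of the semigroup gives $\langle F'^{q-1}F\rangle=\langle\bar\alpha_s^{q-1}P_{s-u}\bar\alpha_u\rangle=\langle F'^q\rangle$. So the third term contributes at most
$$C_q\big(\|\bar\alpha_u\|_q^q-\|\bar\alpha_s\|_q^q\big)\le C_q\big(\|\alpha_r\|_q^q-\|\alpha_{r+s}\|_q^q\big).$$
The fourth term is bounded in the same way. ∎

### 3.4. The controlled walk and the proofs of Lemmas 2.5 and 2.6

The energy estimate in the next proof is the one behind the duality method of Pierre and Schmitt [20].

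*Proof of Lemma 2.5.* Let $c_t(x)$ equal $1$ where $\Delta W_t(x)\ge0$ and $\lambda$ elsewhere. For a bounded invariant source $g$, let $U=\mathcal Sg$ be the unique bounded solution of
$$\partial_tU=c_t\Delta U+g_t,\qquad U_0=0.$$
By (5), $W=\mathcal S\mu$. Also,
$$(\mathcal Sg)_T(x)=E_x\int_0^Tg_{T-r}(X_r)\,dr,\tag{12}$$
where $X$ is the walk that jumps at rate $c_{T-r}(X_r)$ at time $r$.

Multiply the equation by $-\Delta U$, apply $\langle\cdot\rangle$, and integrate in time. This gives
$$\tfrac12\langle-U_T\Delta U_T\rangle+\int_0^T\langle c_t(\Delta U_t)^2\rangle\,dt=-\int_0^T\langle g_t\Delta U_t\rangle\,dt.$$
The first term is nonnegative. In the space-time $L^2$ norm, it follows that $\|\Delta U\|\le\|g\|/\lambda$, and then that $\|\partial_tU\|\le2\|g\|/\lambda$. Hence
$$\|(\mathcal Sg)_T\|_2^2\le\frac{4T}{\lambda^2}\int_0^T\|g_r\|_2^2\,dr.\tag{13}$$

Now take $g_r=\mu_r\mathbf 1\{t\le r<2t\}$ with $t=2^{-j}T$. By (12) and Jensen's inequality,
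$$(\mathcal Sg)_T^{q/2}\le t^{q/2-1}\big(\mathcal S(g^{q/2})\big)_T.$$
Squaring and applying (13),
$$\|(\mathcal Sg)_T\|_q^q\le4\lambda^{-2}\,T\,t^{q-1}M(t)^q.$$
Take $q$th roots and sum over $j\ge1$. ∎

*Proof of Lemma 2.6.* For $g\ge0$ and $0\le v\le T$, we have $J_TP_vg\le eJ_Tg$. By (3), for $0\le r\le T$,
$$\alpha_T\le P_{(1-\lambda)(T-r)}P_{\lambda(T-r)}\alpha_r,\qquad\beta_{T/\lambda}\le P_{(1-\lambda)r}P_{T-r}\beta_r.$$
Apply $J_T$, integrate over $r$, and use the two expressions in (4). We obtain
$$J_T\alpha_T\le\frac eTJ_TW_T,\qquad J_T\beta_{T/\lambda}\le\frac eTJ_TW_T.$$
Since $P_T=(I-T\Delta)P_TJ_T$, estimate (2) gives $\|P_Tg\|_q\le C_q\|J_Tg\|_q$. The lemma now follows from
$$\|\alpha_{2T/\lambda}\|_q\le\|P_T\alpha_T\|_q,\qquad\|\beta_{2T/\lambda}\|_q\le\|P_T\beta_{T/\lambda}\|_q.\qquad∎$$

## 4. Proof of main results on unimodular graphs

### 4.1. Upper bounds on $\rho_t$

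*Proof of Theorem 1.3.* Since $\gamma<1$, Minkowski's inequality and $(H_{q,\gamma})$ give $\|f_t\|_q\le Ct^{-\gamma}$ for all $t>0$. Fix $T_0$, and let
$$Q=\sup_{0<t\le T_0}t^\gamma N(t)^{1/q}.$$
This is finite because $N$ is bounded. As $\rho_t\le D\|\alpha_t\|_q$, it suffices to bound $Q$ independently of $T_0$. Below, $n$ is a positive integer and $s=t/n$. Constants $C_n$ may depend on $n$, while constants $C$ do not.

(a) Apply Lemma 2.4 with $r=t+(k-1)s/2$ for $k=0,\dots,2n-1$. The intervals $[r+s/2,r+s]$ cover $[t,2t]$. The drops $N(r)-N(r+s)$ sum to at most $2N(t/2)$, and $r/s\le2n$. Since $\mu_{r+u}\le\nu_{r,u}$, for $t\le T_0$ we get
$$M(t)\le Cn^{-1/q}N(t/2)^{1/q}+C_n\|f_s\|_q\le(Cn^{-1/q}Q+C_n)\,t^{-\gamma}.$$
By Lemmas 2.5 and 2.6, whenever $2T/\lambda\le T_0$,
$$N(2T/\lambda)^{1/q}\le(Cn^{-1/q}Q+C_n)\,T^{-\gamma}\sum_{j\ge1}2^{-j(1-1/q-\gamma)}.$$
The series converges because $\gamma<1-1/q$. Thus $Q\le Cn^{-1/q}Q+C_n$. Choosing $n$ large bounds $Q$.

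(b) Assume $\lambda\ge1/2$ and $2t\le T_0$. For some $r\in\{t,t+s,\dots,2t-s\}$, we have $N(r)-N(r+s)\le N(t)/n$. By Lemma 2.4, there is $u\in[s/2,s]$ with
$$\|\nu_{r,u}\|_q\le(Cn^{-1/q}Q+C_n)\,t^{-\gamma}.$$
By (5),
$$P_u\alpha_r-P_{\lambda u}\beta_r=(P_u-P_{\lambda u})\alpha_r+(1-\lambda)\Delta P_{\lambda u}W_r.$$
Estimate (2) bounds the norm of the right side by $C(1-\lambda)(\|\alpha_r\|_q+\|W_r\|_q/u)$. By (4), $\|W_r\|_q\le\int_0^{2t}N^{1/q}\le CQt^{1-\gamma}$. So this norm is at most $Cn(1-\lambda)Qt^{-\gamma}$.

Both $\alpha_{r+u}$ and $\beta_{r+u}$ are at most $\nu_{r,u}+|P_u\alpha_r-P_{\lambda u}\beta_r|$, and $N(2t)\le N(r+u)$. Hence
$$Q\le C\big(n^{-1/q}+n(1-\lambda)\big)Q+C_n,$$
where $C$ depends only on $q$ and $\gamma$. Choose $n$ large, and then $\lambda_0$ close to $1$, so that the coefficient of $Q$ is at most $1/2$. ∎

### 4.2. Lower bounds

*Proof of Theorem 1.4.* Apply $\langle\cdot\rangle$ to Lemma 2.2 and use $\langle W_t\rangle=\mathbb EV_t$. ∎

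*Proof of Theorem 1.1.* Let $\gamma=d_s/4$. The hypothesis on $q$ says that $\gamma<1-1/q$, so Theorem 1.3(a) gives $\rho_t\le Ct^{-\gamma}$. By Theorem 1.4 and the monotonicity of $\rho_t$, for $L,t\ge1$,
$$c(Lt)^{1-\gamma}\le\mathbb EV_{Lt}\le Ct^{1-\gamma}+Lt\rho_t.$$
Fixing $L$ large gives $\rho_t\ge c't^{-\gamma}$. ∎

### 4.3. Percolation clusters and fractals

*Proof of Theorem 1.2.* Let $\hat p_n(x)$ be the discrete-time analogue of $p_t(x)$. Lemma A.1 transfers estimates between the two.

(a) The incipient infinite cluster is the local limit, as the percolation parameter increases to its critical value, of the cluster of the origin biased by its size [12]. These biased clusters are unimodular, so the limit is too.

Kozma and Nachmias [17, Section 2] prove the following for the intrinsic ball $B(r)$ about the root. For $u\ge1$, each of the events
$$|B(r)|\le r^2/u,\qquad|B(r)|\ge ur^2$$
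has probability at most $C/u$. Moreover, the resistance from the root to the boundary of $B(r)$ is at most $r/u$ with probability at most $C/\sqrt u$. By [5, Proposition 1.3], these estimates imply that $n^{2/3}\hat p_{2n}(\mathbf 0)$ and its reciprocal are tight. Thus $\mathbb E\sqrt{p_t(\mathbf 0)}\ge ct^{-1/3}$.

For the upper bound, apply Lemma A.2 with $r=\lceil ut^{1/3}\rceil$. For $u,t\ge1$,
$$\mathbb P\big(p_t(\mathbf 0)>4ut^{-2/3}\big)\le\mathbb P\big(|B(r)|\le r^2/u^3\big)\le Cu^{-3}.$$
Hence $\mathbb Ep_t(\mathbf 0)\le Ct^{-2/3}$. Theorem 1.1 applies with $d_s=4/3$ and $q=2$.

(b) The cluster is unimodular [1]. Barlow [3, Theorem 1] proves that $p_t(\mathbf 0)\asymp t^{-d/2}$, with deterministic constants, for $t$ beyond a random time with a stretched exponential tail. Therefore $(H_{q,d/4})$ holds for every $q$, and so does the lower bound required in Theorem 1.1. For $d\le3$, apply that theorem. For $d\ge4$, apply Theorem 1.3(a) with any $\gamma<1$ and $q$ large.

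(c) The tree is translation invariant, hence unimodular. By [4, Theorem 1.7], $n^{8/13}\hat p_{2n}(\mathbf 0)$ has bounded mean and converges in law to a limit that is not almost surely zero. Theorem 1.1 applies with $d_s=16/13$ and $q=2$.

(d) On the infinite gasket graph, $\hat p_{2n}(x)\asymp n^{-\log3/\log5}$ uniformly in $x$ [14]. Almost surely, every ball of the local limit is isomorphic to a ball of that graph, so the same bounds hold in the limit. Apply Theorem 1.1 with $d_s=2\log3/\log5$ and $q=2$. ∎

## 5. Rate-dependent behavior on layered graphs

Fix $\delta>0$, and set
$$\ell_j=2^j,\qquad L_j=2^{\lceil(1+\delta/2)j\rceil}.$$
Let $\omega$ be a pair of independent Haar-distributed $2$-adic integers, so that $\omega\bmod L_j$ is uniform for every $j$. Define
$$\mathcal C_j=\{z\in\mathbb Z^2:(z+\omega)\bmod L_j\in[0,\ell_j)^2\},\qquad\mathcal C=\bigcup_{j\ge j_0}\mathcal C_j,$$
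where $j_0=j_0(\delta)$ is large. Each $\mathcal C_j$ is a periodic array of squares and has density at most $\ell_j^{-\delta}$.

Write the vertices of $\mathbb Z^4$ as $(z,y)\in\mathbb Z^2\times\mathbb Z^2$. For each $z\in\mathcal C$, delete all edges inside $\{z\}\times\mathbb Z^2$, and add four loops at each of its vertices. Call the resulting graph $G_\delta$. It is $8$-regular, translation invariant, and ergodic. It is connected because $\mathcal C\ne\mathbb Z^2$ almost surely.

The $z$-coordinate $Z_t$ of a rate-1 walk on $G_\delta$ is a rate-$\frac12$ walk on $\mathbb Z^2$. Given $Z$, the $y$-coordinate is a rate-$\frac12$ walk run for time
$$\tau_t=\int_0^t\mathbf 1\{Z_u\notin\mathcal C\}\,du.$$
By symmetry, $W_t$ depends only on $z$. On such functions, $\Delta$ is the generator of $Z$.

### 5.1. Return probabilities

**Lemma 5.1.** *The graph $G_\delta$ satisfies $(H_{q,\gamma})$ whenever $q>1$ and $\gamma<\min\big(1,\frac12+\frac\delta{2q}\big)$.*

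*Proof.* The description of the walk gives
$$p_t(\mathbf 0)\le C\,\mathbb E_G\Big[\frac{\mathbf 1\{Z_t=0\}}{1+\tau_t}\Big]\le\frac Ct.\tag{14}$$
Fix a small $\eta>0$, and take $t$ large. Let $\mathcal C'$ be the union of those $\mathcal C_j$, $j\ge j_0$, with $\ell_j\le t^{1/2-\eta}$.

The two coordinates of $Z_u$ are independent, and each lies in a given residue class modulo $L$ with probability at most $1/L+C/\sqrt u$. Thus, from any starting point and for $u\ge t^{1-\eta}/2$,
$$P(Z_u\in\mathcal C')\le C\sum_{j\ge j_0,\ \ell_j\le t^{1/2-\eta}}\Big(\frac{\ell_j^2}{L_j^2}+\frac{\ell_j^2}u\Big)\le C2^{-\delta j_0}+Ct^{-\eta}\le\frac12.$$
So in each time block of length $t^{1-\eta}$, the conditional expected fraction of time spent outside $\mathcal C'$ is at least $1/4$. By Azuma's inequality, $Z$ spends at least $t/8$ of $[0,t]$ outside $\mathcal C'$, except with probability $e^{-ct^\eta}$.

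Let $E_t$ be the event that $\mathcal C\setminus\mathcal C'$ meets the box $[-t^{1/2+\eta},t^{1/2+\eta}]^2$. The walk leaves this box by time $t$ with probability at most $Ce^{-ct^{\eta}}$. Off $E_t$, (14) therefore gives $p_t(\mathbf 0)\le Ct^{-2}$. Finally,
$$\mathbb P(E_t)\le C\sum_{\ell_j>t^{1/2-\eta}}\frac{(\ell_j+t^{1/2+\eta})^2}{L_j^2}\le Ct^{-\delta/2+(4+\delta)\eta}.$$
Hence $\mathbb E\,p_t(\mathbf 0)^{q/2}\le Ct^{-q}+Ct^{-q/2-\delta/2+(4+\delta)\eta}$, and $\eta$ is arbitrary. ∎

### 5.2. Slowly decaying subsolutions

For a smooth function $g$ on $[0,\infty)$, write
$$\mathcal Dg=\xi g''+g',\qquad\mathcal B_\kappa g=\Phi(\mathcal Dg)+\xi g'+\kappa g.$$
Call $\kappa>0$ *admissible* for $\lambda$ if there are $\xi_0>0$ and a smooth, strictly decreasing $g$ such that $g(\xi_0)=0$ and $\mathcal B_\kappa g>0$ on $[0,\xi_0]$.

**Lemma 5.2.** *(a) For each $0<\lambda<1$, some $\kappa<1$ is admissible.*

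*(b) Each $\kappa>0$ is admissible for all sufficiently small $\lambda$.*

*Proof.* (a) Put $\mathcal Lg=\mathcal Dg+\xi g'+g$, so that $\mathcal B_1g=\mathcal Lg+(1-\lambda)(\mathcal Dg)^-$. Direct calculation gives
$$\mathcal De^{-\sigma\xi}=\sigma(\sigma\xi-1)e^{-\sigma\xi},\qquad\mathcal Le^{-\sigma\xi}=(\sigma-1)(\sigma\xi-1)e^{-\sigma\xi}.$$
Let $\epsilon=(1-\lambda)/4$ and $g_\sigma=e^{-\sigma\xi}+\epsilon e^{-2\xi}$. For $\xi>1/2$, we have $\mathcal Lg_1>0$. For $\xi\le1/2$, we have $\mathcal Lg_1\ge-\epsilon$ and $\mathcal Dg_1\le-\frac12e^{-1/2}<-\frac14$. Thus $\mathcal B_1g_1>0$ everywhere.

Choose $\sigma\in(1,2)$ so close to $1$ that $\mathcal B_1g_\sigma>0$ on $[0,1]$. On $[1,\infty)$ we have $\mathcal Lg_\sigma>0$, and $\mathcal Lg_\sigma/g_\sigma\to\infty$ as $\xi\to\infty$. For large $\xi_0$, it follows that $\mathcal B_1g_\sigma>g_\sigma(\xi_0)$ on $[0,\xi_0]$. Then $g=g_\sigma-g_\sigma(\xi_0)$ satisfies $\mathcal B_1g>0$ on $[0,\xi_0]$. By compactness, this persists for $\kappa$ slightly below $1$.

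(b) Let $k=\kappa/3$ and $\xi_0=k/2$. For small $\epsilon>0$, put $v=(\epsilon+\xi)^{-k}$ and $g=v-v(\xi_0)$. On $[0,\xi_0]$,
$$g\ge0,\qquad\xi g'\ge-kv,\qquad\mathcal Dg=kv\,\frac{k\xi-\epsilon}{(\epsilon+\xi)^2}.$$
Where $v\ge2v(\xi_0)$, we have $\kappa g\ge\kappa v/2>kv$. Elsewhere, $\epsilon+\xi>2^{-1/k}\xi_0$. There the last fraction equals $k/\xi+o(1)$ uniformly as $\epsilon\to0$, and $k/\xi\ge2$, so $\mathcal Dg>kv$.

Thus $(\mathcal Dg)^++\xi g'+\kappa g>0$ on $[0,\xi_0]$. By compactness, $\mathcal B_\kappa g>0$ there for small $\lambda$. ∎

**Proposition 5.3.** *If $\kappa$ is admissible for $\lambda$, then on $G_\delta$,*
$$\mathbb EV_T\ge cT^{(1-\delta\kappa)/(2+\delta)}\qquad\text{for all large }T.$$

*Proof.* Let $g$ and $\xi_0$ witness admissibility. Take the largest $j$ with $L_j^2\le T$, and write $\ell=\ell_j$. Then $L_j^2\asymp T$ and $\ell\asymp T^{1/(2+\delta)}$. Let $z_0$ be a lattice point nearest to the center of a square of $\mathcal C_j$, and set $t_0=\ell^2\min(1,1/(8\xi_0))$.

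Suppose that $|z-z_0|\le\ell/4$. With probability bounded below, a walk from $(z,y)$ stays over this square until time $t_0$. On that event its $y$-coordinate does not move, so it is confined to $\ell^2$ vertices. The Cauchy–Schwarz inequality gives $p_{2t_0}((z,y))\ge c/\ell^2$. By Lemma 2.2,
$$W_{t_0}(z)\ge c_1\ell\qquad\text{for }|z-z_0|\le\ell/4.\tag{15}$$

For $t\ge t_0$, define
$$\Psi_t(z)=\frac{c_1\ell}{g(0)}\Big(\frac{t_0}t\Big)^\kappa g(\xi),\qquad\xi=\frac{2|z-z_0|^2}t.$$
By (15) and the choice of $t_0$, we have $\Psi_{t_0}\le W_{t_0}$ everywhere. Here $\Delta$ is $\frac18$ times the sum of the second differences in the two coordinates of $z$. Taylor's formula gives, uniformly for $\xi\le\xi_0$,
$$\Phi(\Delta\Psi_t)-\partial_t\Psi_t=\frac{c_1\ell}{g(0)}\,t_0^\kappa\,t^{-\kappa-1}\big(\mathcal B_\kappa g(\xi)+O(t^{-1/2})\big).$$
This is positive for all $t\ge t_0$ once $T$ is large.

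We claim that $\Psi_t\le W_t$ for $t\ge t_0$. On a bounded time interval, $\Psi_t-W_t$ can be positive at only finitely many sites. At a positive spatial maximum, $\Psi_t>0$, so $\xi<\xi_0$, and also $\Delta\Psi_t\le\Delta W_t$. By (5), at such a point,
$$\partial_t(\Psi_t-W_t)\le\Phi(\Delta\Psi_t)-\Phi(\Delta W_t)\le0.$$
Thus $\max_z(\Psi_t-W_t)^+$ is nonincreasing, which proves the claim.

It follows that $W_T\ge c\ell(\ell^2/T)^\kappa$ within distance $c\sqrt T$ of each $z_0$. These centers have spacing $L_j\asymp\sqrt T$, so the root lies in such a region with probability bounded below. Since $\mathbb EV_T=\langle W_T\rangle$, the proposition follows. ∎

### 5.3. Proofs of Theorems 1.5 and 1.6

*Proof of Theorem 1.5.* Take $\delta=1$. For any $\gamma\in(0,1)$, Lemma 5.1 gives $(H_{q,\gamma})$ with $q>1$ close enough to $1$. Theorem 1.3(b) then gives $\overline\theta(\lambda)\le1-\gamma$ for all $\lambda$ near $1$, including $\lambda=1$. Since $\mathbb EV_t$ is positive and increasing, $\underline\theta\ge0$. This proves (a).

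Lemma 5.1 also gives $(H_{3,\gamma})$ for every $\gamma<2/3$. By Theorem 1.3(a), $\overline\theta(\lambda)\le1/3$ for every $\lambda>0$. Proposition 5.3 gives $\underline\theta(\lambda)\ge(1-\kappa)/3$ for every admissible $\kappa$. The two parts of Lemma 5.2 now prove (b) and (c). ∎

*Proof of Theorem 1.6.* The hypotheses give $\gamma>1/2$ and $q<1/(1-\gamma)$. So we can choose $\delta>0$ with
$$q(2\gamma-1)<\delta<\frac{2\gamma-1}{1-\gamma}.$$
By the first inequality and Lemma 5.1, $G_\delta$ satisfies $(H_{q,\gamma})$. The second inequality says that $1/(2+\delta)>1-\gamma$. Choose $\kappa>0$ so small that $(1-\delta\kappa)/(2+\delta)>1-\gamma$, and apply Lemma 5.2(b) and Proposition 5.3. ∎

## Appendix: Random walk estimates

**Lemma A.1.** *For $t\ge1$,*
$$c\,\hat p_{2\lceil t\rceil}(x)\le p_t(x)\le\hat p_{2\lfloor t/4\rfloor}(x)+e^{-ct}.$$

*Proof.* By the spectral theorem, $\hat p_{2n}(x)$ is nonincreasing and $\hat p_{2n+1}(x)\le\hat p_{2n}(x)$. The number of steps taken by time $t$ is $\operatorname{Poi}(t)$. It is even and at most $2\lceil t\rceil$ with probability bounded below, and it is less than $t/2$ with probability at most $e^{-ct}$. ∎

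**Lemma A.2.** *If $B$ is the ball of radius $r$ about $x$, then $p_t(x)\le2/|B|+r/t$.*

*Proof.* Let $g=p_t(x,\cdot)$. Some $y\in B$ has $g(y)\le1/|B|$. By the spectral theorem, the sum of the squared increments of $g$ over all edges is at most $p_t(x)/t$. Applying Cauchy–Schwarz along a shortest path from $x$ to $y$,
$$p_t(x)\le\frac1{|B|}+\sqrt{\frac{r\,p_t(x)}t}\le\frac1{|B|}+\frac r{2t}+\frac{p_t(x)}2.\qquad∎$$
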